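# Stealthy Delone realizations of all free actions of ℝᵈ, d ≥ 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Björklund proved that every essentially free ergodic action of $\mathbb R^d$, $d\ge2$, is isomorphic to a Delone point process whose Bartlett spectrum vanishes at the origin to any prescribed finite order. We prove that the spectrum can be made to vanish identically on a ball of radius $c_d\rho^{1/d}$. This holds at every intensity $\rho$, without ergodicity, and compatibly with rotations. In particular, isotropic mixing stealthy point processes exist. For translation actions we obtain large explicit gaps. In dimension one, where stealth is obstructed, we determine the exact threshold for the spectral decay that every flow can achieve, and we replace logarithmic discrepancy by arbitrarily slow growth.

## 1. Introduction

### 1.1 Setting

Let $K\le O(d)$ be closed, and let $G_K=\mathbb R^d\rtimes K$ act on a standard probability space $(X,\mu)$ by a measure-preserving (p.m.p.) Borel action. A *realization* is a Borel map $x\mapsto P_x$, from an invariant conull Borel set to the nonempty locally finite subsets of $\mathbb R^d$, such that
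$$P_{(v,k).x}=kP_x-v .$$
It is *generating* if it is injective; the point process $P_x$ is then isomorphic to the action. Generating realizations are exactly the return-time maps of $K$-invariant generating translation cross-sections [B1, Prop. 2.2].

Write $\lambda$ or $|\cdot|$ for Lebesgue measure, $\delta_P=\sum_{p\in P}\delta_p$, and $\hat f(\xi)=\int f(y)e^{-2\pi i\xi\cdot y}dy$. The *Bartlett spectrum* is the translation-bounded measure $\sigma$ with $\operatorname{Var}\delta_P(f)=\int|\hat f|^2d\sigma$. The process is *stealthy* if $\sigma$ vanishes near $0$.

At intensity $\rho$, the size of a gap $\Omega$ is customarily measured by $\chi=|\Omega|/(2d\rho)$. Counting degrees of freedom suggests that disordered stealthy configurations are plentiful for $\chi<1/2$ [TZS].

A process is *maximally rigid* if it is determined by its restriction to the complement of any bounded Borel set $A$. It is *linearly maximally rigid* if every centred bounded linear statistic supported in $A$ is an $L^2$-limit of centred linear statistics supported outside $A$ [B3]. This implies linear rigidity of every finite order.

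### 1.2 Best previous results

- For $d\ge2$, Björklund [B1, Thm 1.2] treats essentially free actions with ergodic translations. For each $p$ and each sufficiently large intensity, he obtains a generating Delone realization with $\sigma(B_\varepsilon)=o(\varepsilon^{2p})$. He leaves open whether stronger suppression constrains the dynamics.
- Stealthy generating realizations are known for actions induced from a lattice [B2]. These are never weakly mixing. The existence of even one weakly mixing stealthy point process in dimension $d\ge2$ is stated as open in [B2, §1.2]; see also [LR, Question 5.2].
- Lotz and Klatt [LK] construct isotropic point processes with suppression of any finite order, and a stealthy random field with continuous spectral density.
- For $d=1$, [B1] gives logarithmic interval discrepancy and $\sigma([-\varepsilon,\varepsilon])=O(\varepsilon^2\log^2(1/\varepsilon))$. Sublogarithmic discrepancy is left open.

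I know of no later improvement of these results.

### 1.3 New results

**Theorem A.** *Let $d\ge2$. There are constants $c,C>0$, depending only on $d$, with the following property. For every closed $K\le O(d)$, every essentially free p.m.p. action of $G_K$ and every $\rho>0$, there is a generating realization of intensity $\rho$ such that, for all $x$ in its domain:*

1. *$\widehat{\delta_{P_x}}=\rho\delta_0$ on the ball $B_{c\rho^{1/d}}$. In particular $\sigma(B_{c\rho^{1/d}})=0$.*
2. *$P_x$ is $c\rho^{-1/d}$-separated and $C\rho^{-1/d}$-dense, and some bijection $P_x\to\rho^{-1/d}\mathbb Z^d$ moves no point by more than $C\rho^{-1/d}$.*

*The process is maximally rigid and linearly maximally rigid, and $\operatorname{Var}\#(P\cap B_r)=O(r^{d-1})$.*

The order $\rho^{1/d}$ of the gap is optimal, by the density bound of [B2] or by [CCV, Thm 3.1].

**Corollary 1.** *For every $d\ge2$ there is an isometry-invariant stealthy Delone point process isomorphic to the Poisson process. It is mixing of all orders, and its Bartlett spectrum is absolutely continuous.*

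*Proof.* Apply Theorem A with $K=O(d)$ to the Poisson process, which almost surely has no symmetries. Its translation action is mixing of all orders and has Lebesgue spectral type on mean-zero functions. The spectral measure of the centred statistic $\delta_P(f)$ is $|\hat f|^2\sigma$, so $\sigma\ll\lambda$. ∎

For translation actions we can say much more about the size of the gap. Let $P^*=\Lambda+\{a_1,\dots,a_m\}$ be a union of $m$ distinct cosets of a lattice $\Lambda$, with dual lattice $\Lambda^*$. Put
$$V(\xi)=\big(e^{-2\pi i\xi\cdot a_1}\xi,\dots,e^{-2\pi i\xi\cdot a_m}\xi\big)\in\mathbb C^{dm}.$$
Call a compact set $\Omega=-\Omega$ containing $0$ a *regular gap* of $P^*$ if:

- **(R1)** $\sum_je^{-2\pi i\kappa\cdot a_j}=0$ for all nonzero $\kappa\in\Omega\cap\Lambda^*$;
- **(R2)** for each coset of $\Lambda^*$, the vectors $V(\xi)$ are linearly independent as $\xi$ ranges over the nonzero points of the coset in $\Omega$.

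Condition (R1) says that $P^*$ is stealthy on $\Omega$. Condition (R2) says that the linearized constraints are independent.

**Theorem B.** *Let $d\ge2$, let $\Omega$ be a regular gap of a periodic set $P^*$ of density $\rho$, and let $0<\varepsilon<1$. Every essentially free p.m.p. action of $\mathbb R^d$ has a generating realization with $\widehat{\delta_{P_x}}=\rho\delta_0$ on a fixed neighbourhood of $\Omega$. Each $P_x$ equals $\Phi(P^*)$ for a map $\Phi$ with $\operatorname{Lip}(\Phi-\mathrm{id})\le\varepsilon$. The rigidity and variance conclusions of Theorem A also hold.*

**Corollary 2.** *At every intensity $\rho$, every essentially free p.m.p. action of $\mathbb R^d$ has a generating Delone realization with any one of the following gaps:*

1. *for $d=2$, any centred square with $\chi<1/2$;*
2. *for $d=2$, any centred disc with $\chi<\pi/(4\sqrt3)=0.453\ldots$;*
3. *for $d\ge2$, any centred ball of radius less than half the minimal distance of a lattice of covolume $\rho$;*
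4. *as $d\to\infty$, a centred ball of radius $(1+o(1))\sqrt{d/(2\pi e)}\,\rho^{1/d}$.*

No stationary, locally square-integrable point process has a gap of radius greater than $(1/\pi+o(1))\sqrt d\,\rho^{1/d}$ [CCV, Prop. 3.2]. So in high dimensions, prescribing the dynamics costs a factor less than $1.32$ in the radius. We do not determine the optimal constant, and we make no isotropy claim in Corollary 2.

**Theorem C.** *Let $g:(0,1]\to(0,1]$ be nondecreasing, with $g(\varepsilon)/\varepsilon$ nonincreasing and*
$$\int_0^1 g(\varepsilon)\,\frac{d\varepsilon}{\varepsilon}=\infty. \tag{1}$$
*Let $\omega:[0,\infty)\to[1,\infty)$ be nondecreasing and unbounded. At every intensity $\rho>0$, every essentially free p.m.p. action of $\mathbb R$ has a generating, uniformly Delone, maximally rigid realization such that*
$$\sigma([-\varepsilon,\varepsilon])=O(\varepsilon^2g(\varepsilon)),\qquad \big|\#(P_x\cap I)-\rho|I|\big|\le C\,\omega(|I|)$$
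*for all $x$ in its domain and all bounded intervals $I$.*

For example, $\sigma([-\varepsilon,\varepsilon])=O(\varepsilon^2/\log(1/\varepsilon))$ is always attainable.

Both conclusions are sharp. If the integral in (1) converges, summing the spectral bound over dyadic shells gives $\int_{0<|\xi|<1}\xi^{-2}d\sigma<\infty$. For an ergodic flow this forces a nonzero eigenvalue [B2, Thm 1.1]. Bounded discrepancy also forces one [B1, Prop. 3.9]. Neither is possible for a weakly mixing flow.

### 1.4 Method and credit

We start from a point set whose difference from Lebesgue measure is a divergence. Moving the points changes it by another divergence. We cancel the two at low frequencies by a contraction on bounded vector fields. Working with fields avoids inverting the divergence at frequency zero. The same contraction writes the state $x$ into an auxiliary frequency band, which gives generation.

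Producing an exact spectral gap by a fixed-point argument goes back to Kargaev [Kar] and Kolountzakis–Lev [KL], who treat perturbations of $\mathbb Z$ that decay at infinity. Framed cross-sections and rounding along a forest come from [B1]. Filtering a cross-section to obtain a stealthy random measure appears in [B2]. Section 5.3 is a volume-preserving variant of the construction behind Katok's representation theorem [Kat]. Section 7 uses stopped dyadic martingales in the spirit of Kahane [Kah].

## 2. Preliminaries

We discard invariant null sets, and so assume that actions are free. Objects indexed by the points of a Borel family of locally finite sets are handled through Lusin–Novikov enumerations. The finite rules, integrals and pointwise limits used below then preserve Borel dependence on $x$.

For a scalar or vector measure $\nu$, put $\|\nu\|_*=\sup_z|\nu|(z+[0,1)^d)$. For tempered distributions, $T\equiv_UT'$ means that $\hat T=\hat T'$ on the open set $U$.

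**Scaling.** If $\tilde P_x$ is equivariant for the rescaled action $(v,k)*x=(hv,k).x$, then $h\tilde P_x$ is equivariant for the original action. So any construction that works for all actions can be dilated by any factor $h$.

### 2.1 Framed nets

Let $Z\subset X$ be Borel. A *return* of $x$ is an element $(a,k)\in G_K$ with $(a,k).x\in Z$. It has *position* $p=k^{-1}a$, *frame* $r_p=k^{-1}$ and *label* $c_p=(a,k).x$. Replacing $x$ by $(v,\ell).x$ sends these to $\ell p-v$, $\ell r_p$ and $c_p$. Moreover
$$x=(-p,r_p).c_p. \tag{2}$$

**Lemma 2.1.** *For every $L>0$ there is a Borel set $Z$ such that, for each $x$, distinct returns have positions at least $L$ apart and the positions are $2L$-dense.*

*Proof.* Take a separated cocompact Borel cross-section [CGMT, Thm A.3]. Its positions are $R$-dense for some $R$. Let $Z'$ be the union of its translates by a finite $L/2$-dense subset of $\bar B_R$. The positions of $Z'$ are $L/2$-dense, and only finitely many returns have positions in a given bounded set.

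Join distinct points $c$ and $(a,k).c$ of $Z'$ when $|a|<L$. Here $|a|$ is the distance between the corresponding positions. This Borel graph is locally finite, so it has a Borel maximal independent set [KST]. Let $Z$ be such a set. ∎

We call the resulting family of positions, frames and labels an *$L$-net*.

### 2.2 Seeds

A *seed* of density $\rho$ and range $R$ is a locally finite set $P$ together with probability measures $\lambda_p$ supported in $\bar B(p,R)$, for $p\in P$, such that $\sum_p\lambda_p=\rho\lambda$. Put $\nu=\rho^{-1}\delta_P$ and define the *flux*
$$\Xi=\rho^{-1}\sum_{p\in P}\int (y-p)\int_0^1\delta_{p+t(y-p)}\,dt\;\lambda_p(dy).$$
For a test function $f$ we have $\langle\Xi,\nabla f\rangle=\lambda(f)-\nu(f)$. Also, a segment $[p,y]$ can meet a unit cube only if $y$ is within $R$ of that cube. Hence
$$\operatorname{div}\Xi=\nu-\lambda,\qquad \|\nu\|_*\le(1+2R)^d,\qquad\|\Xi\|_*\le R(1+2R)^d. \tag{3}$$

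The set $P$ is $R$-dense. It also has a bijection onto $\rho^{-1/d}\mathbb Z^d$ with displacement at most $R+\sqrt d\rho^{-1/d}$. Indeed, the masses that the $\lambda_p$ give to the cubes of that lattice form a doubly stochastic matrix with finitely many nonzero entries in each row and column. Hall's theorem gives a perfect matching in its support.

### 2.3 Consequences of a gap

The following facts are essentially known; see [GL] for maximal rigidity.

**Lemma 2.2.** *Suppose a uniformly separated realization satisfies $\delta_{P_x}\equiv_U\rho\lambda$ for all $x$, where $U$ is a symmetric open neighbourhood of $0$. Then its intensity is $\rho$, $\sigma(U)=0$, and $\operatorname{Var}\#(P\cap B_r)=O(r^{d-1})$. It is maximally rigid and linearly maximally rigid.*

*Proof.* If $\hat f\in C_c^\infty(U)$, then $\delta_{P_x}(f)=\rho\int f$ for all $x$. This gives the intensity and $\sigma(U)=0$.

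The ball variance is $\int|\widehat{1_{B_r}}|^2d\sigma$ [B1, Lemma 2.1]. It is at most $Cr^{d-1}\int_{U^c}|\xi|^{-d-1}d\sigma$, and the integral is finite because $\sigma$ is translation bounded.

A compactly supported measure whose Fourier transform vanishes on $U$ is zero, by analyticity. Hence two configurations that agree outside a bounded set $A$ are equal. The recovery map is Borel by the Lusin–Souslin theorem.

Finally, let $Y\in L^2$ be orthogonal to all centred statistics supported outside $A$. The measure $B\mapsto\mathbb E[Y(\#(P\cap B)-\rho|B|)]$ is concentrated on $A$, and its Fourier transform vanishes on $U$. So it is zero, and $Y$ is also orthogonal to the centred statistics supported in $A$. ∎

## 3. Exact correction and encoding

**Lemma 3.1.** *Let $O\subset\mathbb R^d$ be open and nonempty, and let $n\ge1$. There is $L$ with the following property. If a signed measure $N$ with $\|N\|_*<\infty$ is supported on a union of $n$ sets, each $L$-separated, and $\hat N=0$ on $O$, then $N=0$.*

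*Proof.* Choose $B(\xi_0,(2n+2)r)\subset O$ and a Schwartz function $k$ with $k(0)=1$ and spectrum in $B_r$. Take $L$ so large that $\sum_{s\in S\setminus\{s'\}}|k(s'-s)|\le1/2$ for every $L/2$-separated set $S$ and every $s'\in S$. The matrix $(k(s'-s))$ is then invertible on $\ell^\infty(S)$. Thus any bounded data on $S$ are interpolated by a function $\sum_sc_sk(\cdot-s)$ with bounded coefficients. Such a function has spectrum in $\bar B_r$, and all its derivatives are bounded.

Let $S_1,\dots,S_n$ be the given sets, and fix $z\in\mathbb R^d$. Interpolation gives $f_i$ with $f_i(z)=1$ and $f_i=0$ on $S_i\setminus B(z,L/2)$. The open ball $B(z,L/2)$ contains at most one point $s$ of $S_i$. If there is one and $s\ne z$, multiply $f_i$ by $\sin(2\pi\zeta\cdot(y-s))$, where $|\zeta|<r$ is chosen so that this factor is nonzero at $z$.

The Schwartz function
$$f(y)=e^{-2\pi i\xi_0\cdot y}\,k(y-z)\prod_if_i(y)$$
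has spectrum in $-O$. It vanishes on $\operatorname{supp}N\setminus\{z\}$, and $f(z)\ne0$. Therefore $0=N(f)=f(z)N(\{z\})$, so $N(\{z\})=0$. ∎

For the next proposition, fix the following data:

- a constant $A$;
- a symmetric open set $U$, and a symmetric compact set $\Omega$ with $0\in\Omega\subset U$;
- real $d\times d$ matrix-valued Schwartz functions $Q,M_1,\dots,M_m$ with
$$\xi^T\hat Q(\xi)=\xi^T\qquad(\xi\in U). \tag{4}$$

If $K$ is nontrivial, assume also that $U$ and $\Omega$ are centred balls and that the kernels are radial multiples of the identity.

**Proposition 3.2.** *There are $\delta_*,C>0$, depending only on these data, with the following property. Consider an equivariant Borel family of seeds of density $\rho$, whose points are split equivariantly and in a Borel way into $m$ classes. Let $\nu=\nu_1+\dots+\nu_m$ be the corresponding splitting. Suppose that $0<\delta\le\delta_*$ and that, for every $x$, we have $\|\nu\|_*\le A$ and*
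$$\Big\|Q*\sum_j(M_j*w)\nu_j-Q*w\Big\|_\infty\le\tfrac14\|w\|_\infty\quad\text{for all }w\in C_b(\mathbb R^d;\mathbb R^d), \tag{5}$$
$$\|Q*\Xi\|_\infty\le\delta. \tag{6}$$
*Then there are equivariant Borel families of vector fields $u_j$, with $\|u_j\|_\infty+\operatorname{Lip}u_j\le C\delta$, such that*
$$\nu'_x=\sum_j(\mathrm{id}+u_j)_*\nu_j$$
*satisfies $\nu'_x\equiv_{U_0}\lambda$ on a fixed symmetric neighbourhood $U_0$ of $\Omega$. Moreover, $x\mapsto\nu'_x$ is injective.*

*Proof.* **Step 1: the signal.** Choose a nonzero real even Schwartz function $\psi$ with $\hat\psi\in C_c^\infty(U\setminus\Omega)$. Take it radial if $K$ is nontrivial. Let $L\ge3$ satisfy Lemma 3.1 for $O=\{\hat\psi\ne0\}$ and $n=2(d+1)$. Take an $(L+2)$-net and a Borel injection $b:X\to(0,1)$, and put
$$N_x=\sum_{p\in\text{net}}\Big(b(c_p)\,\delta_p+\sum_{i=1}^d i\,\delta_{p+r_pe_i}\Big).$$

The atoms of mass less than $1$ give the positions and labels. The nearby atoms give the frames. By (2), $N_x$ determines $x$. Its support is a union of $d+1$ sets, each $L$-separated.

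Define
$$e=Q*\Xi-\delta\,\nabla\psi*N_x .$$
By (6), $\|e\|_\infty\le C_0\delta$.

**Step 2: the contraction.** For $w\in C_b(\mathbb R^d;\mathbb R^d)$ put $u_j=M_j*w$. Then $\|u_j\|_\infty+\operatorname{Lip}u_j\le C_1\|w\|_\infty$. Define the vector measure
$$J(w)=\sum_j\int u_j(y)\int_0^1\delta_{y+tu_j(y)}\,dt\;\nu_j(dy).$$
The fundamental theorem of calculus gives
$$\sum_j(\mathrm{id}+u_j)_*\nu_j-\nu=-\operatorname{div}J(w). \tag{7}$$

We look for a fixed point of
$$T(w)=e-Q*J(w)+Q*w .$$
Write $T(w)=e-\mathcal Lw-E(w)$, where $\mathcal L$ is the linear operator estimated in (5) and
$$E(w)(z)=\sum_j\int\theta(z-y,u_j(y))\,\nu_j(dy),\qquad\theta(y,a)=\int_0^1\big(Q(y-ta)-Q(y)\big)a\,dt .$$
For $|a|\le1$ we have $\|\partial_a\theta(y,a)\|\le C|a|(1+|y|)^{-d-1}$. Since $\|\nu\|_*\le A$, it follows that
$$\|E(w)-E(w')\|_\infty\le C_2\max(\|w\|_\infty,\|w'\|_\infty)\,\|w-w'\|_\infty$$
whenever $\|w\|_\infty,\|w'\|_\infty\le1/C_1$.

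Choose $\delta_*$ so that $2C_0C_1\delta_*\le1$ and $2C_0C_2\delta_*\le1/4$. On the closed ball of radius $2C_0\delta$, the map $T$ is $\frac12$-Lipschitz. Since $T(0)=e$, it preserves that ball. Let $w=\lim_nT^n(0)$ be its fixed point. Each iterate is equivariant and jointly Borel in $(x,z)$, so the same holds for $w$ and the $u_j$.

**Step 3: the gap.** By (4), $\operatorname{div}(Q*S)\equiv_U\operatorname{div}S$ for every vector-valued tempered distribution $S$. Taking the divergence of $w=T(w)$ therefore gives $\operatorname{div}J(w)\equiv_U\operatorname{div}e$. With (3) and (7),
$$\nu'_x-\lambda=\operatorname{div}\Xi-\operatorname{div}J(w)\equiv_U\delta\,\Delta\psi*N_x. \tag{8}$$
The Fourier transform of the right side vanishes on $U_0=U\setminus\operatorname{supp}\hat\psi$, which contains $\Omega$.

**Step 4: injectivity.** If $\nu'_x=\nu'_{x'}$, then (8) gives $\hat N_x=\hat N_{x'}$ on $O$. Lemma 3.1 gives $N_x=N_{x'}$, and hence $x=x'$. ∎

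## 4. Proof of Theorem A

The next lemma is the rounding argument of [B1, §4], with constants independent of the action. We use the following result [CGMT, Thm 2.1]:

> An aperiodic locally finite p.m.p. Borel graph, almost none of whose components is two-ended, has a Borel spanning subforest almost all of whose components are one-ended.

**Lemma 4.1.** *For $d\ge2$ there are $\rho_0,s>0$, depending only on $d$, such that every essentially free p.m.p. action of $G_K$ has an equivariant Borel family of $s$-separated seeds of density $\rho_0$ and range $9$.*

*Proof.* Take a $1$-net, and join net points at distance at most $6$. Any path in $\mathbb R^d$ can be followed by a path in this graph: subdivide it into steps of length at most $2$, and choose net points within distance $2$ of the subdivision points. The complement of a ball is path connected, so the graph is connected and one-ended.

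The corresponding Borel graph on the cross-section preserves the finite transverse measure, because $G_K$ is unimodular. Transverse null sets have $\mu$-null saturation [CGMT, Prop. A.8]. So, off an invariant null set, we obtain an equivariant spanning forest with one-ended components.

Orient each tree towards its end. Every net point then has one parent, a bounded number of children, and, by König's lemma, finitely many descendants.

Let $W_p$ be the Voronoi cell of $p$, so that $B(p,\frac12)\subset W_p\subset\bar B(p,2)$. Let $\ell_p$ be normalized Lebesgue measure on $W_p$, and put $\rho_0=2/|B_{1/2}|$. Let $T_p$ be the sum of $\rho_0|W_q|$ over $p$ and its descendants, and let $\theta_p$ be the fractional part of $T_p$. Define
$$\beta_p=(\rho_0|W_p|-\theta_p)\,\ell_p+\sum_{q\text{ child of }p}\theta_q\,\ell_q .$$

These are positive measures with $\sum_p\beta_p=\rho_0\lambda$, and $\beta_p$ is supported in $\bar B(p,8)$. Its mass is
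$$n_p=\lfloor T_p\rfloor-\sum_{q\text{ child of }p}\lfloor T_q\rfloor .$$
This is a positive integer, bounded by a constant $n_*=n_*(d)$.

Replace $p$ by the $n_p$ points $p+\frac{j}{4n_*}r_pe_1$, $0\le j<n_p$, and give each of them the measure $\beta_p/n_p$. This is the required seed, with $s=1/(4n_*)$. ∎

*Proof of Theorem A.* By scaling, for each $h\le1/9$ there are equivariant $sh$-separated seeds $P^0_x$ of density $\rho_0h^{-d}$ and range $9h$. By (3), $\|\nu\|_*\le3^d$ and $\|\Xi\|_*\le3^{d+2}h$.

In Proposition 3.2 take $m=1$, $A=3^d$, $\Omega=\bar B_1$ and $U=B_2$. Let $\hat Q$ and $\hat M$ be smooth, compactly supported, real radial multiples of the identity, with $\hat Q=I$ on $U$ and $\hat M=I$ on $\operatorname{supp}\hat Q$. Then $\|Q*\Xi\|_\infty\le Ch$.

Let $u=M*w$. Since $Q*u=Q*w$,
$$\big(Q*(u\nu)-Q*w\big)(z)=\int Q(z-y)u(y)\,(\nu-\lambda)(dy).$$
Substitute $\nu-\lambda=\operatorname{div}\Xi$ and integrate by parts. The result is at most $Ch\|w\|_\infty$ in norm.

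All constants here depend only on $d$. Fix $h=h(d)$ so small that Proposition 3.2 applies and yields a field with $\|u\|_\infty+\operatorname{Lip}u\le1/2$. Put
$$P_x=(\mathrm{id}+u)(P^0_x).$$
The map $\mathrm{id}+u$ is injective, and $P_x$ is $sh/2$-separated. With the old measures $\lambda_p$, it is a seed of range at most $3/2$. The proposition shows that $x\mapsto P_x$ is injective and that $\delta_{P_x}\equiv_{B_1}\rho_0h^{-d}\lambda$.

Section 2.2 and Lemma 2.2 give the remaining assertions at the intensity $\rho_0h^{-d}$. This intensity depends only on $d$, so scaling gives the theorem for every $\rho$. ∎

## 5. Proof of Theorem B

Let $F$ be a half-open fundamental parallelepiped of $\Lambda$ centred at $\frac1m\sum_ja_j$. Make $P^*$ a seed by giving the point $\gamma+a_j$ the normalized Lebesgue measure on $\gamma+F$. Its classes are the cosets $\Lambda+a_j$.

We first find kernels for which the left sides of (5) and (6) vanish on this seed. We then deform the seed to fit the action.

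### 5.1 The kernels

**Lemma 5.1.** *There are a symmetric open set $U\supset\Omega$ and real Schwartz kernels $Q,M_1,\dots,M_m$ satisfying (4) such that, for every translate of the periodic seed,*
$$Q*\Xi=0,\qquad Q*\sum_j(M_j*w)\nu_j=Q*w\quad(w\in C_b). \tag{9}$$

*Proof.* **Independence near $\Omega$.** Put $\Omega_\tau=\Omega+\bar B_\tau$ and $V_l(\xi)=(e^{-2\pi i\xi\cdot a_j}e_l)_{j\le m}$, so that $V(\xi)=\sum_l\xi_lV_l(\xi)$. For $\eta\in\mathbb R^d$, form a family $\mathcal V_\tau(\eta)$ as follows. Each $\xi\in(\eta+\Lambda^*)\cap\Omega_\tau$ contributes $V(\xi)$ if $|\xi|>\tau$, and contributes $V_1(\xi),\dots,V_d(\xi)$ if $|\xi|\le\tau$.

We claim that all these families are linearly independent when $\tau$ is small. Otherwise there are dependent families with $\tau_n\to0$. By periodicity we may assume $\eta_n\to\eta$, where either $\eta\notin\Lambda^*$ or $\eta=0$. We may also assume that the finite set $\{\kappa\in\Lambda^*:\eta_n+\kappa\in\Omega_{\tau_n}\}$ does not depend on $n$. Its elements satisfy $\eta+\kappa\in\Omega$.

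If $\eta\notin\Lambda^*$, the families converge to one that is independent by (R2). This is a contradiction.

If $\eta=0$, the vectors $V(\kappa)$ with $\kappa\ne0$ are independent by (R2), and orthogonal to all $V_l(0)$ by (R1). So for large $n$ the vectors $V_l(\eta_n)$ and $V(\eta_n+\kappa)$, $\kappa\neq0$, are independent. The point $\eta_n$ contributes either the $V_l(\eta_n)$ or one nonzero combination of them. This is again a contradiction.

Fix such a $\tau$, small enough also that $\Omega_\tau\cap\Lambda^*=\Omega\cap\Lambda^*$ and $\bar B_{2\tau}\cap\Lambda^*=\{0\}$.

**The kernel $Q$.** Let $U=\Omega+B_{\tau/2}$. Choose smooth real even functions $\alpha$ and $\beta$, supported in $\Omega_\tau$ and $B_\tau$ respectively, with $\alpha=1$ on $U$ and $\beta=1$ near $0$. Put
$$\hat Q(\xi)=\alpha(\xi)\Big(\beta(\xi)I+(1-\beta(\xi))\frac{\xi\xi^T}{|\xi|^2}\Big).$$
Then $Q$ is a real Schwartz kernel satisfying (4).

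Let $c_\kappa$, $\kappa\in\Lambda^*$, be the Fourier coefficients of the periodic flux $\Xi$. The centring of $F$ gives $c_0=0$. For nonzero $\kappa\in\Omega_\tau$, (3) and (R1) give $\kappa\cdot c_\kappa=0$. Hence $\hat Q(\kappa)c_\kappa=0$ for every $\kappa$, which means $Q*\Xi=0$.

**The kernels $M_j$.** We seek smooth compactly supported matrix functions $\hat M_j$ such that
$$\hat Q(\eta+\kappa)\,Y_\kappa(\eta)=0\qquad(\eta\in\mathbb R^d,\ \kappa\in\Lambda^*), \tag{10}$$
where
$$Y_\kappa(\eta)=\frac1m\sum_je^{-2\pi i\kappa\cdot a_j}\hat M_j(\eta)-1_{\kappa=0}\,I .$$

Fix $\eta_0$. For $\eta$ near $\eta_0$, (10) follows from these finitely many equations:

- $(\eta+\kappa)^TY_\kappa(\eta)=0$ for those $\kappa$ with $\eta_0+\kappa\in\Omega_\tau\setminus\bar B_\tau$;
- $Y_\kappa(\eta)=0$ for the $\kappa$, if any, with $|\eta_0+\kappa|\le\tau$.

Column by column, this is a linear system in $dm$ unknowns. At $\eta=\eta_0$ its rows are the vectors of $\mathcal V_\tau(\eta_0)$, with the $j$th block multiplied by $e^{2\pi i\eta_0\cdot a_j}/m$. So it has full row rank, and hence a smooth solution, near $\eta_0$.

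Outside $\Omega_\tau$, the choice $\hat M_j=0$ solves (10). Since (10) is an affine condition, a partition of unity gives a global smooth solution with compact support.

Now apply Poisson summation. For all $a,y,z$,
$$\begin{aligned}
&\rho^{-1}\sum_j\sum_{p\in\Lambda+a_j+a}Q(z-p)M_j(p-y)\\
&\qquad=\sum_{\kappa\in\Lambda^*}e^{2\pi i\kappa\cdot(z-a)}\int\hat Q(\eta+\kappa)\big(Y_\kappa(\eta)+1_{\kappa=0}I\big)e^{2\pi i\eta\cdot(z-y)}d\eta=Q(z-y).
\end{aligned}$$
Since $Q$ is real, we may replace each $M_j$ by its real part. Integrating against $w(y)\,dy$ gives (9). ∎

### 5.2 Deformed seeds

Let $\epsilon\le1/2$. An *$\epsilon$-model* is the image of the periodic seed, with its classes and measures, under a volume-preserving diffeomorphism $\Psi$ satisfying $\|\nabla\Psi-I\|_\infty\le\epsilon$. All models are seeds of density $\rho$ and of a common range $R$. Call a seed *$\epsilon$-flat* if on each bounded set its points, with their classes and measures, agree with those of some $\epsilon$-model.

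**Lemma 5.2.** *For an $\epsilon$-flat seed, the left sides of (5) and (6) are at most $C\epsilon\|w\|_\infty$ and $C\epsilon$, with $C$ independent of the seed and of $\epsilon$. Its point set is $\Psi(P^*)$ for some map $\Psi$ with $\operatorname{Lip}(\Psi-\mathrm{id})\le\epsilon$.*

*Proof.* First consider a model. Fix $z$ and put $a=z-\Psi^{-1}(z)$. Then
$$|\Psi(y)-(y+a)|\le\epsilon|y+a-z|,\qquad|\Psi(y)-\Psi(p)-(y-p)|\le\epsilon|y-p| .$$
Up to the factor $\rho^{-1}$, a point $p\in\Lambda+a_j$ contributes to $Q*\sum_j(M_j*w)\nu_j$ and to $Q*\Xi$, at $z$, the terms
$$Q(z-\Psi p)\,(M_j*w)(\Psi p)\quad\text{and}\quad\int\!\!\int_0^1Q\big(z-(1-t)\Psi p-t\Psi y\big)(\Psi y-\Psi p)\,dt\,\lambda_p(dy).$$

Replace $\Psi$ by translation by $a$. By the mean value theorem and the rapid decay of $Q$ and $\nabla Q$, the second term changes by at most $C\epsilon(1+|p+a-z|)^{-d-1}$. The first changes by at most $\|w\|_\infty$ times this amount. Summing over $p$ and using (9) proves both bounds for models.

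By (3), the contribution of points far from $z$ is uniformly small. So the bounds pass to flat seeds.

For the last assertion, take models $\Psi_n$ that agree with the seed on $B_n$. Precompose them with translations in $\Lambda$ so that $\Psi_n(0)$ stays bounded. These maps are uniformly bi-Lipschitz, and a locally uniform subsequential limit is the required $\Psi$. ∎

### 5.3 Flat seeds for every action

**Lemma 5.3.** *Let $d\ge2$ and $0<\epsilon\le1/2$. Every essentially free p.m.p. action of $\mathbb R^d$ has an equivariant Borel family of $\epsilon$-flat seeds.*

*Proof.* **Moving a cube.** Put $\eta_n=2^{-n-2}$. Choose $\vartheta_n\in C_c^\infty((-1,1)^d)$ equal to $1$ on $(1-\eta_n)[-1,1]^d$. For $v\in F$, consider the vector field
$$(X_{n,v})_i(y)=\frac1{d-1}\sum_j\partial_j\big(\vartheta_n(y)(v_iy_j-v_jy_i)\big).$$
It is divergence free by antisymmetry, and it equals $v$ on $(1-\eta_n)[-1,1]^d$.

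Let $H_{n,v}$ be the time-one map of the field $X_{n,v}(y/L_n)$. It preserves volume and is the identity outside a compact subset of $(-L_n,L_n)^d$. Choose $L_n$ so large that $\eta_nL_n\ge3\sqrt dL_{n-1}$ and, for all $v\in F$:

- $\|\nabla H_{n,v}-I\|_\infty\le\epsilon$;
- $H_{n,v}(y)=y+v$ whenever $y+v$ is within distance $1$ of $(1-2\eta_n)[-L_n,L_n]^d$.

**Towers.** We use the Rokhlin lemma for free $\mathbb R^d$-actions ([Li]; see [S, Thm 6.1]). For each $n$ it gives an equivariant Borel family of disjoint cubes $S=c_S+[-L_n,L_n)^d$ that covers the origin with probability greater than $1-\eta_n$.

Call these the cubes of level $n$, and call $S^\circ=c_S+(1-2\eta_n)[-L_n,L_n]^d$ the *core* of $S$. The *children* of $S$ are the cubes of level $n-1$ contained in $S^\circ$.

We define volume-preserving diffeomorphisms $\Psi_S$, equal to the identity outside $S^\circ$. At level $1$ take the identity. At higher levels, for each child $T$ of $S$, let $v_T\in F$ be congruent to $c_T-c_S$ modulo $\Lambda$. Let $H_T$ be $H_{n-1,v_T}$ recentred at $c_T$. Put $\Psi_S=\Psi_T\circ H_T$ on each child $T$, and $\Psi_S=\mathrm{id}$ elsewhere.

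If $H_T(y)\in T^\circ$, then $H_T$ is a translation near $y$. Otherwise $\Psi_T$ is the identity near $H_T(y)$. So distortion does not accumulate, and $\|\nabla\Psi_S-I\|_\infty\le\epsilon$ by induction.

Attach to $S$ the model defined by $y\mapsto\Psi_S(c_S+y)$. For a child $T$,
$$\Psi_S(c_S+y)=\Psi_T(c_S+v_T+y)$$
whenever either side lies in $T^\circ$. Moreover $c_S+v_T\in c_T+\Lambda$. Thus the models of $S$ and $T$ agree at all points more than $R$ inside $T^\circ$.

**The limit.** With probability at least $(1-\eta_n)(1-3\eta_n)^d$, the ball $B(0,\eta_nL_n)$ lies in a core of level $n$. By the Borel–Cantelli lemma, the following invariant condition holds almost surely: for every $r$ and all large $n$, the ball $B(0,r+2\sqrt dL_{n-1})$ lies in the core of a cube $S_n$ of level $n$.

For such $x$, the cube $S_{n-1}$ is a child of $S_n$ for all large $n$. So the models of the $S_n$ stabilize on every bounded set, and their limit is an $\epsilon$-flat seed. Moving the origin changes only finitely many of the $S_n$, so the limit is equivariant. ∎

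*Proof of Theorem B.* Take the kernels of Lemma 5.1 and the seeds of Lemma 5.3. By Lemma 5.2, Proposition 3.2 applies for small $\epsilon$, with $\delta=C\epsilon$. It moves each point by $O(\epsilon)$.

Since $P^*$ is uniformly separated, the moved points are $\Phi(P^*)$ with $\operatorname{Lip}(\Phi-\mathrm{id})=O(\epsilon)$. For small $\epsilon$ this is at most $\varepsilon$, so in particular no two points collide. Proposition 3.2 gives the gap and generation, and Lemma 2.2 gives the rest. ∎

## 6. Proof of Corollary 2

Regularity and $\chi$ are invariant under rotations and under $(P^*,\Omega)\mapsto(tP^*,\Omega/t)$. So it suffices to exhibit regular gaps at one density. In every example $\Omega\cap\Lambda^*=\{0\}$, so only (R2) needs checking, and only for the nonzero cosets.

**A planar determinant.** Let $d=m=2$, $a_1=0$, $a_2=a$, and $\zeta(\kappa)=e^{-2\pi i\kappa\cdot a}$. After rescaling the second block, the vectors belonging to a coset $\xi+\Lambda^*$ are $(1,\zeta(\kappa))\otimes(\xi+\kappa)$.

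Let $\kappa_1,\kappa_2$ be a basis of $\Lambda^*$. Write $\xi=-s\kappa_1-t\kappa_2$ and $\zeta_i=\zeta(\kappa_i)$. In this basis, the four vectors with $\kappa=0,\kappa_1,\kappa_2,\kappa_1+\kappa_2$ have determinant
$$-t(1-t)\zeta_1(\zeta_2^2+1)+s(1-s)\zeta_2(\zeta_1^2+1)+2(t-s)(1-s-t)\zeta_1\zeta_2,$$
by Laplace expansion along the first two columns. Since $(\zeta_i-1)^2=-\zeta_i|\zeta_i-1|^2$, this equals
$$\zeta_1\zeta_2\Big(t(1-t)|\zeta_2-1|^2-s(1-s)|\zeta_1-1|^2\Big). \tag{11}$$

**(1) Squares.** Take $\Lambda=\mathbb Z^2$ and $\Omega=[-r,r]^2$ with $\frac12\le r<1$. Choose $a$ so that $\zeta_1=-1$ and $\zeta_2\ne1$ is close to $1$.

A coset meets $\Omega$ in one point, two adjacent points, or the four corners of a unit square. Two adjacent points have different phases, so their vectors are independent. For four points we have $s,t\in[1-r,r]$, and (11) is nonzero once $|\zeta_2-1|^2<16r(1-r)$. Here $\rho=2$, so $\chi=r^2/2$, which tends to $1/2$ as $r\to1$.

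**(2) Discs.** Let $\Lambda^*$ be the triangular lattice with minimal distance $1$, so that $\rho=\sqrt3$. Let $\Omega=\bar B_r$ with $r<1$.

Choose $a$ so that the phases at the vertices of a basic triangle of $\Lambda^*$ form a triangle, inscribed in the unit circle, with sides in the ratio $4:6:9$. Then the values of $|\zeta(\kappa)-1|^2$ for the three pairs $\pm\kappa$ of minimal vectors differ pairwise by factors greater than $2$.

The origin lies in a closed basic triangle of the given coset. A point of the coset at distance less than $1$ from the origin is a vertex of this triangle, or the reflection of a vertex in the opposite side. The three reflections are at mutual distance $2$, so at most one of them occurs.

The vectors of the three vertices are independent. Indeed, their phases are distinct, so a linear relation would force all three vertices onto one line through $0$.

Suppose a fourth point occurs. The four points then form a rhombus as in (11), with $\kappa_1,\kappa_2$ minimal vectors at angle $60^\circ$, and all four lie in $B_1$. Write $s=\frac12+p+q$ and $t=\frac12+p-q$. The conditions $|\xi|<1$ and $|\xi+\kappa_1+\kappa_2|<1$ say that
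$$3(\tfrac12+|p|)^2+q^2<1 .$$
Hence $S:=\frac14-p^2-q^2>3|p|$, and $|2pq|\le|p|<S/3$. The numbers $s(1-s)$ and $t(1-t)$ equal $S\mp2pq$. They are therefore positive, with ratio strictly between $1/2$ and $2$, and (11) is nonzero.

Thus $\Omega$ is regular, with $\chi=\pi r^2/(4\sqrt3)$.

**(3) Lattices.** Take $m=1$, and let $\Lambda^*$ be the given lattice. Each coset meets the ball at most once.

**(4) High dimensions.** Let $\Omega$ be the centred ball of volume $1$, and let $\Lambda^*$ be a Haar-random lattice of covolume $1$. By Siegel's mean value formula, the expected number of nonzero lattice points in $\Omega$ is $1$. They come in pairs, so with probability at least $1/2$ there are none.

By the main theorem of [ORW], with high probability every translate of the ball of volume $d^4$ contains at most $m:=2d^4$ lattice points. For large $d$, fix a lattice with both properties.

Choose $a$ with $\kappa\cdot a$ irrational for all nonzero $\kappa\in\Lambda^*$, and put $a_j=ja$ for $1\le j\le m$. A coset has at most $m$ points $\xi$ in $\Omega$, and the numbers $e^{-2\pi i\xi\cdot a}$ are distinct. So (R2) follows from the Vandermonde determinant.

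Finally, $\rho^{1/d}=m^{1/d}\to1$, and the radius of $\Omega$ is $(1+o(1))\sqrt{d/(2\pi e)}$. ∎

## 7. Proof of Theorem C

The hypotheses give $g(t\varepsilon)\asymp g(\varepsilon)$ for fixed $t$, and $\omega$ is arbitrary. By scaling, we may therefore assume $\rho=2$. Put $a_k=g(2^{-k})^{1/2}$. Then
$$a_{k+1}\le a_k\le\sqrt2\,a_{k+1},\qquad a_k\le1,\qquad\sum_ka_k^2=\infty .$$

Choose integers $k_0<k_1<\cdots$ growing so fast that the numbers $w_n=2^{k_{n-1}-n}$, $n\ge1$, satisfy
$$w_1\ge4,\qquad w_{n+1}\ge2w_n,\qquad\omega(w_n)\ge n,$$
and also
$$\sum_{k=k_{n-1}+2}^{k_n}a_k^2\ge3\,a_{k_{n-1}+1}^{-2}. \tag{12}$$

There are equivariant Borel sets $Z_1\supset Z_2\supset\cdots$ in $\mathbb R$ such that the gaps of $Z_n$ have lengths in $[2^{k_n},2^{k_n+2}]$. For $Z_1$ use Lemma 2.1. Then let $Z_{n+1}$ be a Borel maximal $2^{k_{n+1}}$-separated subset of $Z_n$, as in the proof of that lemma. Let $z_n(t)$ be the last point of $Z_n$ at or before $t$.

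### Step 1: lifting the phase differences

We construct equivariant functions $v_n:\mathbb R\to[-1,1]$ with $v_n\equiv z_n-z_{n+1}\pmod 1$ and with small fluctuations at every scale.

On a half-open gap $J$ of $Z_n$, the fractional part $\theta$ of $z_n-z_{n+1}$ is constant. For $k_{n-1}<k\le k_n$, bisect $J$ exactly $k_n-k$ times and call the pieces *intervals of rank $k$*. Their lengths lie in $[2^k,2^{k+2}]$.

Start with $y_{k_n}=0$ on $J$. For $k=k_n,\dots,k_{n-1}+2$, put $y_{k-1}=y_k+D_k$, where on the left and right halves of each interval of rank $k$,
$$D_k=\pm\min\big(a_k,\operatorname{dist}(y_k,\{\theta-1,\theta\})\big).$$
With respect to normalized Lebesgue measure on $J$, this is a martingale in $[\theta-1,\theta]$, absorbed at the endpoints.

At the last rank $k=k_{n-1}+1$, split each interval into two subintervals, one possibly empty. Let $v_n$ equal $\theta$ on the left one and $\theta-1$ on the right one, with the split chosen so that the mean is $y_k$. Put $D_k=v_n-y_k$.

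Thus $v_n=\sum_{k_{n-1}<k\le k_n}D_k$. On each interval of rank $k$, the function $D_k$ has mean zero and at most one interior jump. Let $A_k(t)$ be the supremum of $|D_k|$ on the interval of rank $k$ containing $t$. We claim that
$$\mathbb E\,A_k(t)^2\le a_k^2. \tag{13}$$

This is immediate except at the last rank. There, call a step of the martingale *short* if it starts at a positive distance at most $a_k$ from an endpoint. A short step causes absorption with conditional probability at least $1/2$, so the mean number of short steps is at most $2$. The mean of $\sum D_k^2$ over the martingale steps is at most $1$, by orthogonality.

On a path that is never absorbed, the sum in (12) is at most $\sum D_k^2$ plus the number of short steps. By (12), the unabsorbed proportion of $J$ is therefore at most $a_{k_{n-1}+1}^2$. At the last rank, $A_k\le1$, and $A_k=0$ on absorbed intervals. Stationarity now gives (13).

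### Step 2: the configuration

Let $\tilde v_n(t)$ be the average of $v_n$ over $[t-w_n,t+w_n]$. Then $|\tilde v_n|\le1$ and $|\tilde v_n'|\le1/w_n$.

The endpoints and splitting points of the intervals of rank $k_{n-1}+1$ include $Z_n$ and all jumps of $v_n$. They have intensity at most $2^{-k_{n-1}}$, so they meet $[-2w_n,2w_n]$ with probability at most $4\cdot2^{-n}$. By the Borel–Cantelli lemma, the following invariant condition holds almost surely: on each compact interval, for all large $n$, both $z_n$ and $v_n=\tilde v_n$ are constant.

Consider the functions
$$\varphi_N(t)=t-z_{N+1}(t)-\sum_{n\le N}\tilde v_n(t)\pmod1 .$$
Since $\varphi_N-\varphi_{N-1}\equiv v_N-\tilde v_N$, they stabilize on compact intervals. Their limit $\varphi:\mathbb R\to\mathbb R/\mathbb Z$ is equivariant and Lipschitz, and almost everywhere
$$\varphi'=1-\sum_n\tilde v_n'\in[\tfrac12,\tfrac32].$$

The zeros of $\varphi$ divide $\mathbb R$ into cells of length between $2/3$ and $2$. Each cell has mass $1$ for the measure $\varphi'dt$. The barycentre $c$ of this mass is at least $1/3$ from the ends of the cell. Fix a Borel injection $b:X\to(0,1)$, and let $P_x$ consist of the points
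$$c\pm\frac{1+b(c.x)}{100},$$
two for each cell.

This is a uniformly Delone realization. Points in different cells are more than $1/2$ apart, so the pairs can be recognized. Any one pair determines $c$ and $c.x$, and hence $x$. So $x\mapsto P_x\setminus A$ is injective for every bounded Borel set $A$. This gives generation and, by the Lusin–Souslin theorem, maximal rigidity.

For an interval $I$ we have $|\#(P_x\cap I)-2\int_I\varphi'|\le4$, and
$$\Big|\int_I(\varphi'-1)\Big|\le\sum_n\min\Big(2,\frac{|I|}{w_n}\Big)\le2\,\#\{n:w_n\le|I|\}+2\le2\omega(|I|)+2 .$$
This proves the discrepancy bound. The number of $n$ with $w_n\le|I|$ is also $O(\log(2+|I|))$, so the intensity is $2$.

### Step 3: the spectrum

Let $\varepsilon=2^{-j}$ and $f(t)=e^{-\pi\varepsilon^2t^2}$. Since $\hat f\ge e^{-\pi}/\varepsilon$ on $[-\varepsilon,\varepsilon]$, it suffices to prove
$$\Big\|\tfrac12\delta_P(f)-\int f\Big\|_{L^2(\mu)}\le Ca_j .$$

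Integration by parts gives
$$\tfrac12\delta_P(f)-\int f=\Big(\tfrac12\delta_P(f)-\int f\varphi'\Big)+\sum_n\int f'\tilde v_n .$$
On each cell, $\frac12\delta_P$ and $\varphi'dt$ have the same mass and barycentre. By Taylor's formula, the bracket is at most $C\sum_{\text{cells}}\sup|f''|\le C\varepsilon\le C'a_j$ in absolute value.

By stationarity and Minkowski's inequality, $\|\int f'\tilde v_n\|_2\le\|\int f'v_n\|_2$. It remains to bound $\sum_k\|\int f'D_k\|_2$.

*Case $k\le j$.* Since $D_k$ has mean zero on each interval of rank $k$,
$$\Big|\int f'D_k\Big|\le C2^k\varepsilon^2\int A_k(t)(1+\varepsilon|t|)^{-2}dt .$$
By (13), the $L^2$ norm is at most $Ca_k2^{k-j}\le Ca_j2^{-(j-k)/2}$.

*Case $k>j$.* Write $\int f'D_k=-\sum_sf(s)\Delta_s$, where $\Delta_s$ is the jump of $D_k$ at $s$. Each half-open interval of rank $k$ has length at least $1/\varepsilon$ and contains at most two jumps. Hence $\sum_sf(s)\le C$.

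Each $|\Delta_s|$ is at most the sum of the values of $A_k$ on the two sides of $s$. By (13), the stationary random measure $\sum_s\Delta_s^2\delta_s$ therefore has intensity at most $C2^{-k}a_k^2$. The Cauchy–Schwarz inequality gives
$$\mathbb E\Big|\int f'D_k\Big|^2\le C\,\mathbb E\sum_sf(s)\Delta_s^2\le Ca_k^22^{j-k}\le Ca_j^22^{j-k}.$$

In both cases $\|\int f'D_k\|_2\le Ca_j2^{-|k-j|/2}$. Summing over $k$ gives $\sigma([-\varepsilon,\varepsilon])\le C\varepsilon^2g(\varepsilon)$ for dyadic $\varepsilon$. The general case follows because $g(2\varepsilon)\le2g(\varepsilon)$. ∎

## References

[B1] M. Björklund, *Hyperuniform Delone realizations and rigidity*, arXiv:2608.16547.

[B2] M. Björklund, *Stealthy point processes and lattice induction*, arXiv:2607.25616.

[B3] M. Björklund, *Generic point processes are intermittently hyperuniform and maximally rigid*, arXiv:2611.01975.

[CCV] A. Cohen, H. Cohn, M. Viazovska, *The stealthiest particle configurations in 8 and 24 dimensions*, arXiv:2609.03121.

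[CGMT] C. Conley, D. Gaboriau, A. Marks, R. Tucker-Drob, *One-ended spanning subforests and treeability of groups*, arXiv:2104.07431. Numbering as quoted in [B1].

[GL] S. Ghosh, J. L. Lebowitz, *Generalized stealthy hyperuniform processes: maximal rigidity and the bounded holes conjecture*, Comm. Math. Phys. 363 (2018), 97–110.

[Kah] J.-P. Kahane, *Trois notes sur les ensembles parfaits linéaires*, Enseign. Math. 15 (1969).

[Kar] P. P. Kargaev, *The Fourier transform of the characteristic function of a set, vanishing on an interval*, Mat. Sb. 117 (1982).

[Kat] A. Katok, *The special representation theorem for multi-dimensional group actions*, Astérisque 49 (1977).

[KL] M. N. Kolountzakis, N. Lev, *On non-periodic tilings of the real line by a function*, Int. Math. Res. Not. (2016).

[KST] A. S. Kechris, S. Solecki, S. Todorcevic, *Borel chromatic numbers*, Adv. Math. 141 (1999).

[Li] D. Lind, *Locally compact measure preserving flows*, Adv. Math. 15 (1975).

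[LK] L. Lotz, M. A. Klatt, *Persistence of asymptotic variance under transport: from hyperfluctuation to stealthy hyperuniformity*, arXiv:2605.22803.

[LR] R. Lachièze-Rey, *Hyperuniform random measures, transport and rigidity*, arXiv:2510.18392.

[ORW] O. Ordentlich, O. Regev, B. Weiss, *Bounds on the density of smooth lattice coverings*, arXiv:2311.04644.

[S] K. Slutsky, *Lebesgue orbit equivalence of multidimensional Borel flows*, arXiv:1504.00958.

[TZS] S. Torquato, G. Zhang, F. H. Stillinger, *Ensemble theory for stealthy hyperuniform disordered ground states*, Phys. Rev. X 5 (2015), 021020.
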